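\documentclass[12pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cas}{\mathbf{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}

\title{The $O(N)$ $\sigma$-model as a Wightman Theory:\\ From Matrix Difference Equations to Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $N\geq3$ the spin field of the two-dimensional $O(N)$ $\sigma$-model is constructed from the Zamolodchikov S-matrix. It is a tempered Wightman field, its scattering states are complete, and they reproduce this S-matrix. Its form factors are the unique solution of polynomial growth of the form factor equations in the vector representation. The form factor series of the two-point function converges at all distances. Under scaling to short distances every Wightman function grows at most like a power of a logarithm.
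\end{abstract}

\section{Introduction}

The $O(N)$ $\sigma$-model is the standard two-dimensional example of asymptotic freedom with a dynamically generated mass. Its S-matrix was proposed in \cite{ZZ}. The form factor program \cite{KW,Sm} aims to recover the local fields and their Wightman functions from this S-matrix. Its first step is a system of matrix difference equations, which Babujian, Foerster and Karowski solved for all $N$ by a nested off-shell Bethe ansatz \cite{BFK1}. They then obtained integral formulas for the form factors \cite{BFK2}. The cases $N=3,4$ go back to Smirnov, see \cite{Sm,BN,BW}. These formulas leave open whether the sums over intermediate states converge and define a quantum field theory.

Kozlowski \cite{Ko} proved convergence of the two-point series for the sinh-Gordon model, which has a scalar S-matrix. For the same model Kozlowski and Simon \cite{KS} verified the Wightman axioms under a convergence conjecture. A second approach starts from operators localized in wedges \cite{Sch,Le}. It was extended to matrix-valued S-matrices by Lechner and Sch\"utzenhofer \cite{LS} and by Alazzawi and Lechner \cite{AL}. In \cite{AL} the existence of bounded local observables for $O(N)$ is reduced to a conjectural intertwiner property, and pointlike fields are not constructed. Recently a continuum limit of the $O(3)$ lattice model with a mass gap was constructed in \cite{OA}. That work does not determine the S-matrix.

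In this article we complete the construction of the spin field for all $N\geq3$, without any further hypothesis. The result is Theorem \ref{main}. We never sum explicit form factors. Instead we show that the field is a limit of bounded operators, localized in regions of size $r\to0$, whose norms grow only like a power of $\log(1/r)$. To find them we first construct the $O(N)$ charge of a half-line, in the spirit of the local implementers of \cite{BDL}. The spin form factors appear when one rapidity of this charge is sent to infinity. Such a clustering was observed for $O(3)$ by Smirnov and by Balog and Niedermaier \cite{Sm,BN}, and conjectured for general $N$ by Balog and Weisz \cite{BW}. The idea of approximating point fields by bounded local operators is due to Fredenhagen and Hertel \cite{FH}.

Section \ref{s2} fixes the setting and states two estimates. One says that the form factor equations are rigid in small representations, and the other suppresses states with many particles. In Section \ref{s3} we state the main theorem and construct the form factors and the bounded approximants. Section \ref{s4} treats the Wightman functions and scattering. The longer proofs are in the appendices.

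\section{General setting and the form factor equation}\label{s2}

The letters $C,c$ denote positive constants which may change from line to line. They depend only on $N$ and on test functions which are kept fixed. For a particle number $n\geq1$ and a rapidity cutoff $B\geq2$ the letter $p$ denotes a quantity $(nB)^C$, with the same convention.

\subsection{The $O(N)$ S-matrix}

Let $V=\mathbb{C}^N$, with real basis $e_a$ and bilinear product $v\cdot w$. On $V\otimes V$ we have the permutation $\mathbf P$ and the projections $\Pi_+,\Pi_-,\Pi_0$ onto the symmetric traceless, antisymmetric and invariant tensors. We put $\mathbf K=N\Pi_0$ and
\begin{gather}
\Delta=\frac1{N-2},\qquad \lambda=2\pi\Delta,\qquad b_a(\theta)=\frac{\theta-ia}{\theta+ia},\qquad \mu(\omega)=\frac{1-e^{-\lambda\omega}}{1+e^{-\pi\omega}},\nonumber\\
R(\theta)=\Pi_++b_\lambda(\theta)\Pi_-+b_\lambda(\theta)b_\pi(\theta)\Pi_0 .\label{R}
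\end{gather}
This is the inverse of the normalized R-matrix $\tilde R(\theta/i\lambda)$ of \cite{BFK1}. It is unitary for real $\theta$ and a contraction for $\im\theta\geq0$. The Zamolodchikov S-matrix is
\[
\mathbf S(\theta)=S_+(\theta)R(-\theta),\qquad S_+(\theta)=-\exp\Big(2i\int_0^\infty(1-\mu(\omega))\sin\omega\theta\,\frac{d\omega}\omega\Big).
\]
We also write $S=\mathbf{PS}$. It is analytic and bounded near the physical strip, $S(0)=-1$, and for real $\theta\to\pm\infty$
\begin{equation}\label{Sas}
\mathbf S(\theta)=1-\frac{i\lambda}{\theta}(\mathbf P-\mathbf K)+O(\theta^{-2}).
\end{equation}
The minimal form factor \cite{KW,BFK2} is
\begin{equation}\label{F}
F(\theta)=\exp\int_0^\infty\mu(\omega)\,\frac{1-\cos\omega(\theta-i\pi)}{\sinh\pi\omega}\,\frac{d\omega}{\omega}.
\end{equation}
It extends analytically to a neighborhood of $0\leq\im\theta\leq2\pi$, where it has only two zeros, both simple, at $0$ and $2\pi i$. It satisfies $F(\theta)=S_+(\theta)F(-\theta)=F(2\pi i-\theta)$ and $|F(\theta)|\asymp|\theta|^\Delta$ at infinity.

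The Casimir operator on $V^{\otimes n}$ is
\begin{equation}\label{Cas}
\Cas=n(N-1)+2\sum_{i<j}(\mathbf P-\mathbf K)_{ij}.
\end{equation}
Its values on the vector and the adjoint representation are $N-1$ and $2N-4$.

\subsection{The Fock space and the wedge algebras}

The mass is $1$, and $q(\theta)=(\cosh\theta,\sinh\theta)$ is the one-particle momentum. The Hilbert space $\Hs=\bigoplus_n\Hs_n$, with vacuum $\Omega$, consists of the square integrable sequences of $V^{\otimes n}$-valued functions which obey Watson's equations
\begin{equation}\label{Wat}
\xi_n(\dots\theta_j,\theta_{j+1}\dots)=S_{j,j+1}(\theta_{j+1}-\theta_j)\,\xi_n(\dots\theta_{j+1},\theta_j\dots).
\end{equation}
A translation $U(x)$ multiplies by $\exp(i\sum_jq(\theta_j)\cdot x)$, and $H$ is the Hamiltonian. Boosts shift all rapidities, and $g\in O(N)$ acts by $U(g)=g^{\otimes n}$. The antiunitary $J$ conjugates and reverses the order of the particles. With $P_n$ the projection onto $\Hs_n$, put
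\[
z^\dagger(h)\xi_n=\sqrt{n+1}\,P_{n+1}(h\otimes\xi_n),\qquad z[h]\xi_n=\sqrt n\int h(x)\cdot\xi_n(x,\dots)\,dx .
\]
The operators $z'^\dagger,z'$ act in the same way on the last particle. All four are bounded by $\sqrt{n+1}\,\|h\|_2$ on $\Hs_n$. Let $H^2_\pm$ be the $V$-valued Hardy spaces of the strips $0<\pm\im x<\pi$. For $h$ in $H^2_+$ and $H^2_-$, respectively, define
\[
\phi(h)=z^\dagger(h)+z[h(\cdot+i\pi)],\qquad \phi'(h)=z'^\dagger(h)+z'[h(\cdot-i\pi)] .
\]
Write $\tilde f(k)=\int f(x)e^{ik\cdot x}d^2x$. If $f$ is a $V$-valued test function supported in the left (right) wedge, then $h=\tilde f\circ q$ lies in $H^2_+$ ($H^2_-$). We use the following results of \cite{LS,AL}.

\begin{itemize}
\item[(W1)] Let $\M$ be the von Neumann algebra generated by the $e^{i\phi'(\tilde f\circ q)}$ with real $f$ supported in the right wedge. Its commutant is $\M'=J\M J$ and is generated likewise by $\phi$ and the left wedge. The vacuum is cyclic for both.
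\item[(W2)] The modular group of $\M$ consists of the boosts. Thus for $A\in\M$ the $L^2$-valued function $z\mapsto(A\Omega)_n(\theta_1+z,\dots,\theta_n+z)$ is analytic in $-\pi<\im z<0$, continuous on the closure and bounded by $\|A\|$. For $\M'$ this holds in $0<\im z<\pi$.
\item[(W3)] As forms on vectors of finite particle number, $\phi(h)$ commutes with $\M$ and with $\phi'(h')$, and $\phi'(h')$ commutes with $\M'$. This is proved for test functions and extends to $H^2_\pm$ by continuity.
\item[(W4)] One has $[z,z']=0$ and $[z_a(x),z'^\dagger_b(y)]=\delta(x-y)\mathcal T_{ab}(x)$. On $\Hs_n$ the operator $\mathcal T(x)$ multiplies by a product of the $S(\theta_j-x)$. It is bounded and analytic in $-\pi<\im x<0$, and $\mathcal T_{ab}(x-i\pi)=\mathcal T_{ab}(x)^*$ by crossing.
\end{itemize}
Let $\M(s)$ be the translate of $\M$ by $(0,s)$. The algebra of the double cone $O_r=\{|x^0\pm x^1|<r\}$ is $\A_r=\M(-r)\cap\M(r)'$. We do not assume that it is nontrivial.

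\subsection{The form factor equation}

Let $\|\xi\|_{n,B}$ be the $L^2$-norm of $\xi_n$ on $[-B,B]^n$. A sequence $\xi$ obeying (\ref{Wat}) is \emph{tempered} if, for each $n$, this norm grows at most polynomially in $B$. No uniformity in $n$ is required. Let $\mathcal E$ be the space of entire $V$-valued functions which decay faster than any power in each horizontal strip. For $h\in\mathcal E$ the operators $\phi(h),\phi'(h)$ act on tempered sequences.

\begin{definition}
A tempered sequence $\xi$ is a \emph{solution} of the form factor equation if
\begin{equation}\label{FF}
\big(\phi(h)-\phi'(h)\big)\xi=0\qquad\text{for all }h\in\mathcal E .
\end{equation}
\end{definition}

Fix $n$ and $\theta'=(\theta_2,\dots,\theta_n)$. Put $\psi(x)=\xi_n(x,\theta')$ and $\tilde\psi(x)=\xi_n(\theta',x)$, with the last tensor factor of $\tilde\psi$ moved to the front. By (\ref{Wat})
\[
\tilde\psi(x)=T(x)\psi(x),\qquad T(x)=\mathbf S_{1n}(x-\theta_n)\cdots\mathbf S_{12}(x-\theta_2).
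\]
Define $G_j(\theta')$ by $n^{-1/2}\big((z'^\dagger(h)-z^\dagger(h))\xi\big)_{n-1}=\sum_jh(\theta_j)\cdot G_j$. Then $|G_j|\leq2\sqrt N\,|\xi_{n-2}|$, where $\xi_{n-2}$ is evaluated at $\theta'$ without $\theta_j$. Component $n-1$ of (\ref{FF}) reads
\begin{equation}\label{FFc}
\int\Big(h(x+i\pi)\cdot\psi(x)-h(x-i\pi)\cdot\tilde\psi(x)\Big)dx=\sum_jh(\theta_j)\cdot G_j .
\end{equation}
We regard $\psi(x)$ as an element of $\K=L^2([-B,B]^{n-1},V^{\otimes n})$.

\begin{lemma}\label{Lan}
Suppose that (a) $\xi$ is a solution, or (b) $\xi=D\Omega$ with $D\in\A_r$, $r\leq1$. For almost all $\theta'$ the function $\psi$ is meromorphic near $-2\pi\leq\im x\leq0$, with at most simple poles at the points $\theta_j-i\pi$, and
\begin{equation}\label{axioms}
\psi(x-2\pi i)=\tilde\psi(x),\qquad \operatorname*{Res}_{x=\theta_j-i\pi}\psi=\frac{i}{2\pi}G_j,\qquad \psi(\theta_j)=0 .
\end{equation}
In the part $|\re x|\geq B+1$ of this strip, $\|\psi(x)\|_\K$ grows at most polynomially in case (a). In case (b) it is at most $C^n\|D\|\exp(Cr\cosh\re x)$.
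\end{lemma}

The first two relations in (\ref{axioms}) are the usual cyclicity and residue equations. Conversely, for functions of polynomial growth they imply (\ref{FFc}) by the residue theorem. After division by $\prod_{i<j}F(\theta_j-\theta_i)$, Watson's equations and cyclicity become the difference equations of \cite{BFK1}, written for vectors instead of co-vectors.

\subsection{Two lemmas}

\begin{lemma}[Rigidity]\label{Lrig}
Let $\xi_0=0$ and let $\xi$ lie in the spectral subspace $\Cas\leq2N-4$.
\begin{itemize}
\item[(a)] If $\xi$ is a solution, then $\xi_1$ is constant, and $\xi_1=0$ implies $\xi=0$.
\item[(b)] If $\xi=D\Omega$ with $D\in\A_r$ and $L=\log(1/r)\geq1$, then
\[
\|\xi\|_{n,B}\leq e^{p}\big(\|\xi\|_{1,B}+e^{-L/p}\|D\|\big).
\]
For $|\theta|\leq L$ the function $\xi_1(\theta)$ differs from a constant by at most $Cre^{|\theta|}\|D\|$.
\end{itemize}
\end{lemma}

\begin{lemma}[Many particles]\label{Lmany}
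There is an $n_0$ with the following properties.
\begin{itemize}
\item[(a)] If $A\in\M$ and $\|A\|\leq1$, then $|(A\Omega)_n(\theta_1-\frac{i\pi}2,\dots,\theta_n-\frac{i\pi}2)|\leq(Cn)^{Cn}$ for real $\theta$. If $n\geq n_0$ and at least half of the $\theta_j$ lie in $[-n^{1/3},n^{1/3}]$, the bound improves to $\exp(-n^{5/4})$.
\item[(b)] Let $\xi=A\Omega=A'\Omega$ with contractions $A\in\M(-r)$ and $A'\in\M(r)'$. Let $n\geq n_0$, $\log u\leq n^{1/8}$ and $re^{u+1}\leq1$. Then the $L^2$-norm of $\xi_n$ on the set
\[
\{\theta\in[-u,u]^n:\ |\theta_j|\leq n^{1/3}-1\text{ for }j\geq2\}
\]
is at most $e^{-n}$.
\end{itemize}
\end{lemma}

Lemmas \ref{Lan} and \ref{Lrig} are proved in Appendix \ref{aA}, and Lemma \ref{Lmany} in Appendix \ref{aB}.

\section{The $O(N)$ spin field}\label{s3}

For a scalar test function put $f^r(x)=r^{-2}f(x/r)$. For a sequence $\zeta$ let $\zeta(f)$ have the components $\tilde f(\sum_jq(\theta_j))\,\zeta_n(\theta)$.

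\begin{theorem}\label{main}
Let $N\geq3$. There is a constant $\kappa$ such that the following holds.
\begin{itemize}
\item[(i)] For $a=1,\dots,N$ there is exactly one solution $\zeta^a$ of (\ref{FF}) with $\Cas\zeta^a=(N-1)\zeta^a$ and $\zeta^a_1=e_a$. It is boost invariant.
\item[(ii)] There are hermitian scalar fields $\sigma^1,\dots,\sigma^N$ on $\Hs$ which satisfy the Wightman axioms with Schwartz test functions, transform as an $O(N)$ vector, and obey $\sigma^a(f)\Omega=\zeta^a(f)$.
\item[(iii)] The incoming and the outgoing Haag--Ruelle states of $\sigma$ each span $\Hs$. The scattering operator factorizes, and its two-particle part is the Zamolodchikov S-matrix.
\item[(iv)] The form factor series of the two-point function at spacelike distance $r$,
\[
W(r)=\sum_n\int|\zeta^a_n(\theta)|^2\,e^{-r\sum_j\cosh\theta_j}\,d^n\theta ,
\]
converges for all $r>0$. For $r\leq\frac12$ and all test functions $f_1,\dots,f_m$,
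\begin{gather*}
c\,|\log r|\leq W(r)\leq C|\log r|^\kappa,\\
\|\sigma^{a_1}(f_1^r)\cdots\sigma^{a_m}(f_m^r)\Omega\|\leq C(f_1,\dots,f_m)\,|\log r|^{\kappa m}.
\end{gather*}
\end{itemize}
\end{theorem}

Part (iv) says that the spin field has scaling dimension zero, as asymptotic freedom predicts. The proof occupies the rest of this section and Section \ref{s4}.

\subsection{The charge of a half-line}

Let $\tau$ generate the rotations in the plane of $e_1,e_2$, and put $U_t=U(e^{t\tau})$ and $r_k=2^{-k}$. We construct operators which act as $U_t$ to the right of $r_k$ and trivially to the left of $r_{k+1}$.

\begin{lemma}\label{Ltwist}
For $k\geq1$ and $t\in\R$ there are contractions $X_k(t)\in\M(r_{k+1})$ with $X_k(0)=1$ and $Y_k(t):=X_k(t)U_{-t}\in\M(r_k)'$. Uniformly in $t$, the vector $X_k(t)\Omega$ is within $e^{-k}$ of an $\Hs$-valued trigonometric polynomial of degree $d_k=Ck^3$.
\end{lemma}

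\begin{proof}
Let $\mathfrak A=\M(r_k)\otimes_{\max}\M(r_{k+1})'$. Let $\pi_0$ be its natural representation, $\omega$ its vacuum state, and $\beta_t=\operatorname{Ad}U_t\otimes\mathrm{id}$. If $U_t=\sum_le^{ilt}E_l$, then $\omega\circ\beta_t=\sum_le^{-ilt}\omega_l$ with $\omega_l(A\otimes A')=\langle A^*\Omega,E_lA'\Omega\rangle$. Only $n\geq|l|$ particles contribute to $\omega_l$.

By (W2) we may shift all rapidities in the $n$-particle term by $i\pi/2$. The relative translation of the two wedges becomes the factor $\exp(-r_{k+1}\sum\cosh\theta_j)$. The term is then an integral of product functionals, so its norm on $\mathfrak A$ is at most
\[
N^n\int M_n(\theta)^2\,e^{-r_{k+1}\sum\cosh\theta_j}\,d^n\theta ,
\]
where $M_n$ is the bound of Lemma \ref{Lmany}(a). For $n\geq Ck^3$ this is at most $e^{-n}$. Indeed, either $M_n=\exp(-n^{5/4})$, or half of the $|\theta_j|$ exceed $n^{1/3}$ and half of the damping already gives $\exp(-n^{3/2})$. The remaining integral is at most $(Ck)^n$.

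Put $\varrho=\sum_{|l|>d_k}|\omega_l|$, so that $\varrho(1)\leq e^{-2k}$. The absolute values $|\omega_l|$ are $\beta$-invariant, $\omega_l^*=\omega_{-l}$, and $2|\omega_l(x^*x)|\leq(|\omega_l|+|\omega_{-l}|)(x^*x)$. Hence
\[
\tilde\omega:=\sum_{|l|\leq d_k}\omega_l+\varrho\ \geq\ \omega,\qquad\tilde\omega(1)\leq1+e^{-2k},
\]
and $\tilde\omega\circ\beta_t$ is a trigonometric polynomial of degree $d_k$. (Dominating functionals of a similar kind appear in \cite{HS}.)

We factorize it as in the operator Fej\'er--Riesz theorem \cite{Ro}. Complete the polynomials $x(t)=\sum_{j\geq0}x_je^{ijt}$, $x_j\in\mathfrak A$, in the scalar product $\int_0^{2\pi}\tilde\omega(\beta_t(x(t)^*y(t)))\,dt/2\pi$. Left multiplication is a representation $\pi$ of $\mathfrak A$. Multiplication by $e^{it}$ is an isometry $Z$ in its commutant, and $Z^{*j}1=0$ for $j>d_k$. Put
\[
\eta(t)=\sum_{j=0}^{d_k}e^{ijt}(1-ZZ^*)Z^{*j}1 .
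\]
For $l\geq0$ the coefficient of $e^{-ilt}$ in $\langle\eta(t),\pi(x)\eta(t)\rangle$ telescopes to $\langle1,\pi(x)Z^l1\rangle$. Therefore $\langle\eta(t),\pi(x)\eta(t)\rangle=\tilde\omega(\beta_tx)$.

Since $\omega\leq\tilde\omega$, there is an operator $0\leq b_t\leq1$ in $\pi(\mathfrak A)'$ such that $b_t\eta(t)$ represents $\omega\circ\beta_t$. From $(1-b_t)^2\leq1-b_t^2$ we get $\|b_t\eta(t)-\eta(t)\|\leq e^{-k}$. Define isometries by $I_t\,\pi_0(\beta_tx)\Omega=\pi(x)b_t\eta(t)$ and put $X_k(t)=I_0^*I_{-t}$. Then $X_k(t)\pi_0(x)=\pi_0(\beta_tx)X_k(t)$, which gives both localization properties. Finally $X_k(t)\Omega$ is within $e^{-k}$ of $I_0^*\eta(-t)$.
\end{proof}

\begin{proposition}\label{Pcharge}
There is a tempered sequence $\Lambda$ in the adjoint isotypic subspace with
\begin{equation}\label{FFL}
\big(\phi(h)-\phi'(h)\big)\Lambda=\tau h\quad(h\in\mathcal E),\qquad\|\Lambda\|_{n,B}\leq p .
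\end{equation}
There are vectors $\Lambda^{(k)}=A\Omega=A'\Omega$, with $A\in\M$ and $A'\in\M(r_k)'$ of norm at most $Ck^C$, such that $\|\Lambda-\Lambda^{(k)}\|_{n,B}\leq e^{-\sqrt k}$ for $k\geq p$.
\end{proposition}

\begin{proof}
Let $\partial_kf=\sum_jc_jf(t_j)$ be the derivative at $0$ of the trigonometric interpolant of degree $2d_{k+1}+1$ at equidistant nodes. Then $\sum|c_j|\leq Ck^C$. Let $\Pi$ be the adjoint isotypic projection. It acts on operators by a group average, which preserves localization. Put $\Lambda^{(k)}=\Pi\,\partial_kX_k\Omega=\Pi\,\partial_kY_k\Omega$. In this proof $\approx$ denotes equality up to $Ck^Ce^{-k}$.

The operator $X_k(-t)X_{k+1}(t)$ lies in $\M(r_{k+2})\cap\M(r_k)'\subset\A_{r_k}$. Since $X_k(s)$ and $Y_{k+1}(t)$ commute,
\[
X_k(s)X_{k+1}(t)\Omega=Y_{k+1}(t)X_k(s)\Omega .
\]
The left side is close to a trigonometric polynomial in $t$, and the right side to one in $s$. Interpolating in both variables, we find that this vector is $\approx$ a trigonometric polynomial of degree $d_{k+1}$ in each. The chain rule gives
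\[
\Lambda^{(k+1)}-\Lambda^{(k)}\approx D\Omega,\qquad D=\Pi\,\partial_k\big(X_k(-t)X_{k+1}(t)\big)\in\A_{r_k},\qquad\|D\|\leq Ck^C .
\]
The adjoint representation does not occur in $\Hs_0\oplus\Hs_1$. Lemma \ref{Lrig}(b) therefore yields $\|\Lambda^{(k+1)}-\Lambda^{(k)}\|_{n,B}\leq k^Ce^{p-k/p}$. This proves the convergence and its rate. Using $\|\Lambda^{(k)}\|\leq Ck^C$ for $k\leq p$, we also get $\|\Lambda^{(k)}\|_{n,B}\leq p$ for all $k$.

For $h\in\mathcal E$ put $h_k=e^{-ir_k\sinh x}h$. By (W3), in each particle number,
\[
\phi(h)X_k(t)\Omega=X_k(t)h,\qquad\phi'(e^{t\tau}h_k)X_k(t)\Omega=X_k(t)h_k .
\]
On the lines $\im x=0,-\pi$ the $L^2$-norm of $h-h_k$ decays faster than any power of $k$. The same is thus true for each component of $(\phi(h)-\phi'(e^{t\tau}h))X_k(t)\Omega$. Applying $\partial_k$ gives (\ref{FFL}) up to an error which tends to zero. By covariance, the projection $\Pi$ does not change the right side $\tau h$. The uniform bound allows us to let $k\to\infty$.
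\end{proof}

\subsection{Clustering and the spin form factors}

\begin{proposition}\label{Pclus}
The functions $|u|^\Delta\sqrt{n+1}\,\Lambda_{n+1}(u+x,\theta)$ converge as $u\to\pm\infty$, locally in $L^2(dx\,d^n\theta)$, to limits $\xi^\pm_n(\theta)\in V\otimes V^{\otimes n}$. Each component of $\xi^\pm$ with respect to the first factor $V$ is a solution of (\ref{FF}) with $\Cas=N-1$, and
\begin{equation}\label{polylog}
\sum_n\|\xi^\pm\|_{n,B}^2\leq CB^C .
\end{equation}
The functions $\xi_1^+$ and $\xi^-_1$ do not both vanish.
\end{proposition}

The proof is in Appendix \ref{aC}. Since $V$ is irreducible, linear combinations of $O(N)$-translates give solutions $\zeta^a$ with $\zeta^a_1=e_a$ which satisfy (\ref{polylog}). They are unique by Lemma \ref{Lrig}(a), because $N-1\leq2N-4$. Boosts and $J$ map solutions to solutions, so $\zeta^a$ is invariant under both. This proves Theorem \ref{main}(i).

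Energy at most $E$ implies $|\theta_j|\leq\log2E$ for all $j$. Hence (\ref{polylog}) gives the convergence of $W(r)$, its upper bound, and
\begin{equation}\label{normz}
\|\zeta^a(f^r)\|\leq C|\log r|^C\qquad(r\leq\tfrac12).
\end{equation}
The lower bound for $W$ is the one-particle term.

\subsection{Bounded local approximants}

\begin{lemma}\label{Lloc}
Let $f$ be real and supported in $O_r$. Put $\xi=\zeta^a(f)$ and $\mathcal B=\M(r)\vee\M(-r)'$. Then $\langle Q^*\Omega,\xi\rangle=\langle\xi,Q\Omega\rangle$ for all $Q\in\mathcal B$.
\end{lemma}

\begin{proof}
We first show that $\langle\Omega,Q\zeta\rangle=\langle\zeta,Q\Omega\rangle$ for $\zeta=\zeta^a$ and any polynomial $Q$ in the $\phi(h),\phi'(h)$, $h\in\mathcal E$. By (\ref{FF}) and (W3),
\begin{equation}\label{swap}
\phi'(h_1)\cdots\phi'(h_m)\zeta=\phi(h_m)\cdots\phi(h_1)\zeta ,
\end{equation}
and the same holds for $\Omega$. So we may take $Q=\phi(h_1)\cdots\phi(h_m)$. One has $J\phi(h)^*J=\phi'(h(\cdot+i\pi))$. Using $J\zeta=\zeta$ and (\ref{swap}) we obtain
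\[
\langle\zeta,Q\Omega\rangle=\langle\Omega,JQ^*J\zeta\rangle=\langle\Omega,\phi(h_1(\cdot+i\pi))\cdots\phi(h_m(\cdot+i\pi))\zeta\rangle .
\]
With $i\pi$ replaced by $t$ the last expression is entire in $t$, and for real $t$ it is constant by boost invariance. This proves the claim.

By Gaussian smoothing the claim extends to left and right wedge test functions. Translating by $x\in O_r$ and integrating against $f$ gives the lemma for polynomials in the fields which generate $\M(r)$ and $\M(-r)'$. Products of their exponentials have norm convergent power series on $\Omega$. Both sides of the identity are weakly continuous in $Q$, so it holds on $\mathcal B$.
\end{proof}

\begin{proposition}\label{Papp}
For large $k$ there are self-adjoint $A^a_k\in\A_{r_k}$, transforming as an $O(N)$ vector, with $\|A_k^a\|\leq k^C$ and $|(A^a_k\Omega)_1(\theta)-e_a|\leq k^Cr_ke^{|\theta|}$ for $|\theta|\leq k\log2$.
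\end{proposition}

\begin{proof}
Take $r=r_k$, a real $f$ supported in $O_1$ with $\int f=1$, and $\xi=\zeta^1(f^r)$. By Lemma \ref{Lloc}, $Q\Omega\mapsto Q\xi$ $(Q\in\mathcal B)$ is a well defined symmetric operator with dense domain. Its closure $Z$ is affiliated with $\mathcal B'=\A_r$. Let $E$ be the spectral projection of $|Z^*|$ for $(K,\infty)$. Then $A=(1-E)Z$ extends to an element of $\A_r$ with
\[
\|A\|\leq K,\qquad\xi-A\Omega=E\xi,\qquad\|E\Omega\|\leq\|\xi\|/K .
\]
Choose $f_0\geq0$, nonzero, smooth and compactly supported in the right wedge with apex $(0,1)$, and put $h=(\tilde f_0\circ q)\,e_1$. Then $I=\int e_1\cdot h\,d\theta>0$, since the Bessel function $K_0$ is positive, and $\langle h,\xi\rangle\to I$ as $k\to\infty$. The symmetric operator $\phi'(h)$ commutes with $\A_r$. Therefore
\[
\|Eh\|^2=\langle E\Omega,\phi'(h)^2\Omega\rangle\leq C\|\xi\|/K .
\]
For $K=k(1+\|\xi\|)^3$, which is at most $k^C$ by (\ref{normz}), we get $\langle h,A\Omega\rangle\to I$. The same commutation shows that $\langle h,A^*\Omega\rangle$ is the complex conjugate of $\langle h,A\Omega\rangle$. We replace $A$ by its real part and define
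\[
A^a_k=c_k\,N\int_{O(N)}g_{a1}\,U(g)AU(g)^*\,dg ,
\]
with a real $c_k\to1$ chosen such that $\langle h,A^1_k\Omega\rangle=I$. By Schur's lemma $(A^a_k\Omega)_1$ is a scalar function times $e_a$. By Lemma \ref{Lrig}(b) this function is constant up to $k^Cr_ke^{|\theta|}$. Since $h$ decays faster than any exponential, the normalization forces the constant to be $1+O(k^Cr_k)$.
\end{proof}

Let $D_k$ denote $A^a_{k+1}-A^a_k$, or the difference between $A^a_k$ and its image under a fixed boost. There is an $\eta\in(0,1)$ such that for large $k$
\begin{equation}\label{low}
\big\|\mathbf 1\big(H\leq e^{k^\eta}\big)D_k\Omega\big\|\leq Ce^{-k^\eta}.
\end{equation}
To see this put $B=k^\eta+1$. For $n\leq(2B)^3$ apply Lemma \ref{Lrig}(b), where $p\leq k^{1/3}$ if $\eta$ is small. For larger $n$ apply Lemma \ref{Lmany}(b) with $u=B$.

\section{Wightman functions and scattering states}\label{s4}

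For a bounded operator put $A(f)=\int f(x)U(x)AU(x)^*d^2x$. We write $\|f\|_{(l)}$ for a Schwartz seminorm of order $l$. The next lemma transfers (\ref{low}) from the vacuum to other vectors.

\begin{lemma}\label{Lprod}
For all $m$ and $K$ there are $l,C$ and $k_0$ with the following property. Let $0<r\leq1$ and $k\geq k(r):=k_0+|2\log r|^{1/\eta}$. Let $Q_1,\dots,Q_m\in\A_{Cr}$ have norm at most $k^K$. Then
\[
\|D_k(f^r)\,Q_1(f^r_1)\cdots Q_m(f_m^r)\Omega\|\leq Ck^{-K}\|f\|_{(l)}\prod_j\|f_j\|_{(l)} .
\]
The constant in $\A_{Cr}$ may be prescribed.
\end{lemma}

\begin{proof}
Normalize the seminorms to $1$ and put $\epsilon=k^{-\eta/8}$. Cutting off the test functions outside $O_{1/\epsilon}$ changes their $L^1$-norms by $O(\epsilon^{l})$, which is negligible for large $l$. Then $D=D_k(f^r)$ and $Q=\prod_jQ_j(f_j^r)$ lie in $\A_{2r/\epsilon}$. Since $re^{k^\eta}\geq e^{k^\eta/2}$, the bound (\ref{low}) and the decay of $\tilde f$ give $\|D\Omega\|\leq Ce^{-k^\eta/2}$.

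Put $\tilde Q=\sum_{j<l}(\epsilon r)^j(\operatorname{ad}H)^jQ/j!$. This operator is localized like $Q$. The commutators act as derivatives of the test functions, so $\|\tilde Q\|\leq Ck^{Km}$. From $0\leq1-e^{-x}\sum_{j<l}x^j/j!\leq x^l/l!$ for $x\geq0$ we get
\[
\|Q\Omega-e^{-\epsilon rH}\tilde Q\Omega\|\leq C\epsilon^lk^{Km},
\]
which is again negligible.

The function $DU(rx)\tilde Q\Omega$ is analytic in $x^\pm=x^0\pm x^1$ in the upper half-planes and bounded there by a power of $k$. For real $x^+>4/\epsilon$ and $x^-<-4/\epsilon$ the translate of $\tilde Q$ commutes with $D$. There the function is at most $\|\tilde Q\|\,\|D\Omega\|$. Each of these two half-lines has harmonic measure at least $c\epsilon^2$ at $i\epsilon$. The two-constants theorem, applied in each variable, bounds $\|De^{-\epsilon rH}\tilde Q\Omega\|$ by a power of $k$ times $\exp(-c\epsilon^4k^\eta)=\exp(-ck^{\eta/2})$.
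\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)--(iv)]
By Lemma \ref{Lprod} and telescoping, the limits
\begin{equation}\label{lim}
\Psi(f_1,\dots,f_m)=\lim_{k\to\infty}A_k^{a_1}(f_1)\cdots A_k^{a_m}(f_m)\Omega
\end{equation}
exist and are bounded by products of Schwartz seminorms. They also exist if some of the $A_k$ are replaced by fixed local operators. On the span of these vectors define $\sigma^a(f)$ by adding a factor on the left. The relation $A_k(f)^*=A_k(\bar f)$ shows that this is well defined and hermitian.

Covariance under translations and $O(N)$ is inherited from the $A_k$. So is locality, also relative to the fixed local operators, because $r_k\to0$. Boosted operators $A_k$ give the same limit by Lemma \ref{Lprod}, so $\sigma$ is a Lorentz scalar. The spectrum condition and the uniqueness of the vacuum hold on $\Hs$. Cyclicity will follow from (iii).

The vectors $A_k^a\Omega$ converge in each norm $\|\cdot\|_{n,B}$ by Lemma \ref{Lrig}(b), and are bounded by $p$ in that norm uniformly in $k$. For $h\in\mathcal E$ and $h_\pm=e^{\pm ir_k\sinh x}h$ we have $\phi(h_+)A_k\Omega=A_kh_+$ and $\phi'(h_-)A_k\Omega=A_kh_-$. As in Proposition \ref{Pcharge}, the limit is therefore a solution. By uniqueness it equals $\zeta^a$, so $\sigma^a(f)\Omega=\zeta^a(f)$. In particular $W$ is the two-point function.

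For scaled test functions we start the telescoping sum at $k\approx k(r)$. The first term is at most $Ck(r)^{Cm}$, and the rest is bounded by Lemma \ref{Lprod}. This completes (iv).

For (iii) we use the argument of \cite{Le,LS}. Let $h_1,\dots,h_n$ be smooth one-particle functions with disjoint compact supports, ordered from left to right. The mass shell is isolated, so the Haag--Ruelle limits exist. For relatively local fields they depend only on the one-particle vectors \cite{Ar}. We may thus compute them with operators $Q_j(t)$ made from one fixed $A_k$ with large $k$, where $Q_j(t)\Omega=h_j$.

The operator $z^\dagger(h_1)$ is the field $\phi$ smeared with a test function which, up to rapidly decreasing tails, is supported near the trajectory of $h_1$ at time $t$. As $t\to+\infty$, this support lies far to the left of those of $Q_2(t),\dots,Q_n(t)$. By locality and (W3), weakly on vectors of finite particle number and up to errors which vanish in the limit,
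\[
Q_1\cdots Q_n\Omega\simeq Q_2\cdots Q_nz^\dagger(h_1)\Omega\simeq z^\dagger(h_1)Q_2\cdots Q_n\Omega .
\]
By induction the outgoing state is $z^\dagger(h_1)\cdots z^\dagger(h_n)\Omega$. In the same way the incoming state is $z^\dagger(h_n)\cdots z^\dagger(h_1)\Omega$. Each family is total in $\Hs_n$. By (\ref{Wat}) the two are related by the product of the two-particle S-matrices of all pairs. The scattering states lie in the closed span of the vectors (\ref{lim}), so $\Omega$ is cyclic.
\end{proof}

\section{Conclusion}

We have constructed the spin field of the $O(N)$ $\sigma$-model, for all $N\geq3$, as an asymptotically complete Wightman field with the exact S-matrix and with logarithmic short-distance singularities. Any solution of the form factor equations in the vector representation which has polynomial growth is a multiple of its form factors. This applies to the Bethe ansatz integrals of \cite{BFK1,BFK2} whenever they have such growth, which we have not verified for general $N$. Three further questions are not settled here. Our exponent $\kappa$ is far from the value $(N-1)/(N-2)$ which perturbation theory predicts for $W$. The higher Wightman functions are obtained as the limits (\ref{lim}), and we do not prove absolute convergence of their multiple form factor series. Finally, we do not identify the theory for $N=3$ with the lattice limit of \cite{OA}.

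\appendix
\section*{Appendix}

\section{Proof of Lemmas \ref{Lan} and \ref{Lrig}}\label{aA}

\subsection{Analytic continuation}

Put $\psi_j(x)=\frac{i}{2\pi}G_j\,e^{-(x-\theta_j+i\pi)^2}/(x-\theta_j+i\pi)$.

In case (a) subtract $\sum\psi_j(x)$ from $\psi$ and $\sum\psi_j(x-2\pi i)$ from $\tilde\psi$. By the residue theorem the differences satisfy (\ref{FFc}) with right side zero. Replace $h(x)$ by $h(x)e^{-(x-u)^2}$ with real $u$. We obtain two $\K$-valued $L^2$-functions whose Fourier transforms differ by the factor $e^{2\pi\omega}$. By the Paley--Wiener theorem they are the two boundary values of a Hardy function on $-2\pi<\im x<0$. Its norm grows polynomially in $u$.

In case (b) use $\phi(h)\xi=Dh$ for $h\in e^{ir\sinh x}H^2_+$, and $\phi'(h)\xi=Dh$ for $h\in e^{-ir\sinh x}H^2_-$. The first relation reads
\[
\int h(x+i\pi)\cdot\psi(x)\,dx=n^{-1/2}\big(Dh-z^\dagger(h)\xi\big)_{n-1},
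\]
and the right side is bounded by $2\|D\|\,\|h\|_{L^2(\R)}$. Hence each scalar product of $e^{-ir\sinh x}\psi(x)$ with a unit vector of $\K$ is a Hardy function on $-\pi<\im x<0$ of norm at most $C\|D\|$. The boundary value of $\psi$ at $\im x=-\pi$ is given by the right side. Likewise $\tilde\psi$ continues to $0<\im x<\pi$. Define $\psi(x)=\tilde\psi(x+2\pi i)$ for $-2\pi<\im x<-\pi$. In the jump across $\im x=-\pi$ the terms $Dh$ cancel, and what remains is $\sum_jG_j\delta(\re x-\theta_j)$. So $\psi-\sum\psi_j$ is holomorphic in the whole strip.

In both cases $T(x)^{\pm1}$ is analytic and bounded by $C^n$ in a fixed strip around $\R$. The relation $\tilde\psi=T\psi$ therefore continues $\psi$ across both boundary lines. The Hardy bounds and the mean value property give the stated estimates. A holomorphic $\K$-valued function has a version which is holomorphic for almost every $\theta'$.

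It remains to prove $\psi(\theta_j)=0$. We have shown that $\partial\xi_n/\partial\theta_1$ is locally square integrable. By (\ref{Wat}) so are all first derivatives, and $\xi_n$ has traces on the diagonals. The trace on $\theta_j=\theta_{j+1}$ vanishes because $S(0)=-1$. By (\ref{Wat}) the other traces vanish too. This proves Lemma \ref{Lan}.

\subsection{The energy estimate}

For $n=1$ the function $\psi$ is entire and $2\pi i$-periodic. Its Laurent series in $e^x$ gives the statements about $\xi_1$.

Let $n\geq2$ and $L\geq B+4$; for smaller $L$ the estimate in (b) is trivial. In case (a) $L$ is a free parameter. Fix a generic $\theta'\in[-B,B]^{n-1}$. Let $\chi_j$ be a smooth cutoff, supported in the unit disc around $\theta_j-i\pi$ and equal to $1$ near its center. Put
\[
g(x)=\Big(\psi(x)-\sum_j\chi_j(x)\psi_j(x)\Big)\Big/\prod_jF(\theta_j-x).
\]
Since $\psi$ vanishes at $\theta_j$ and $\theta_j-2\pi i$, the function $g$ is smooth on the closed strip. It satisfies $|\bar\partial g|\leq C^n\sum|G_j|$, with support in the discs. For real $s$
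\[
g(s-2\pi i)=R_{1n}(\theta_n-s)\cdots R_{12}(\theta_2-s)\,g(s).
\]

Write $x=s-it$ with $0\leq t\leq2\pi$. Let $\chi(s)$ be a cutoff equal to $1$ for $|s|\leq L-2$ and to $0$ for $|s|\geq L-1$. Define $\varphi(s)$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''=\delta\,\mathbf 1_{[-1,1]}$, where $\delta\in(0,1)$ is chosen below. Put $f=\chi e^{-\varphi}g$. Integration by parts gives
\begin{gather}
\iint\big|e^{-\varphi}(\partial_s-i\partial_t)(\chi g)\big|^2=\mathcal I-\delta\iint_{|s|\leq1}|f|^2,\label{en}\\
\mathcal I=\iint\Big(|\partial_sf|^2+|(\varphi'-i\partial_t)f|^2\Big)+\sum_j\int\big\langle O_jf,\,v_{1j}(\theta_j-s)\,O_jf\big\rangle\Big|_{t=0}ds .\nonumber
\end{gather}
The last sum is the boundary term $\int\im\langle\partial_sf,f\rangle\,ds\big|_{t=0}^{t=2\pi}$. In it $O_j=R_{1,j-1}\cdots R_{12}$, and by (\ref{R})
\[
v(\theta)=-iR(\theta)^*R'(\theta)=\frac{2\lambda}{\theta^2+\lambda^2}(\Pi_-+\Pi_0)+\frac{2\pi}{\theta^2+\pi^2}\Pi_0\ \geq0 .
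\]

We show that the boundary term is coercive. Put $Q=1-\Pi_+$ and $e=\sum_j|Q_{1j}O_jf|$. Since $R-1=(R-1)Q$, we have $|O_jf-f|\leq2e$. Hence $|Q_{1j}f|\leq3e$ and $|\mathbf P_{1j}f-f|\leq6e$, and so $|Q_{ij}f|\leq9e$ for all $i<j$. By (\ref{Cas})
\[
n(n+N-2)-\Cas=2\sum_{i<j}(1-\mathbf P+\mathbf K)_{ij}\leq2N\sum_{i<j}Q_{ij}.
\]
On our subspace the left side is at least $2N-(2N-4)=4$. Therefore $|f|\leq Cne$. For $|s|\leq1$ we have $v(\theta_j-s)\geq cB^{-2}Q$, and thus $\int_{|s|\leq1}|f(s,0)|^2ds\leq p\,\mathcal I$.

Next, $|f(s,t)|\leq|f(s,0)|+\int|(\varphi'-i\partial_t)f|\,dt$. This gives $\iint_{|s|\leq1}|f|^2\leq p\,\mathcal I$. We can therefore choose $\delta=1/p$ such that the right side of (\ref{en}) is at least $\mathcal I/2$. The term $|\partial_sf|^2$ extends the bound to $|s|\leq B$, and the trace inequality yields $\int_{|s|\leq B}|f(s,0)|^2ds\leq p\,\mathcal I$.

The left side of (\ref{en}) has two sources. One is $\bar\partial g$. The other is $\chi'$, on whose support $e^{-\varphi}\leq Ce^{-\delta L}$ and $|g|\leq C^n|\psi|$. For real $|s|\leq B$ we have $|\psi(s)|\leq(CB)^ne^B|f(s,0)|$. Integrating over $\theta'$ we obtain
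\[
\|\xi\|_{n,B}\leq e^p\Big(\|\xi\|_{n-2,B}+e^{-L/p}\sup_{L-2\leq|\re x|\leq L-1}\|\psi(x)\|_\K\Big).
\]
In case (b) the supremum is at most $C^n\|D\|$, and iteration in $n$ gives the claim. In case (a) it grows polynomially in $L$. Letting $L\to\infty$ we see that $\xi_{n-2}=0$ implies $\xi_n=0$. This proves Lemma \ref{Lrig}.

\section{Proof of Lemma \ref{Lmany}}\label{aB}

Let $A\in\M$, $\|A\|\leq1$ and $\xi=A\Omega$.

\subsection{The tube}

We need the following fact, which is due to \cite{Le,AL}; see also \cite{BC}. The function $\xi_n$ is the boundary value of a function holomorphic in the tube $-\pi<\im x_1<\dots<\im x_n<0$, and
\begin{equation}\label{tube}
|\xi_n(x)|\leq(Cn/d)^{Cn},
\end{equation}
where $d$ is the smallest gap in this chain of inequalities. We include a proof with these constants.

As a form, $A$ has a unique expansion
\[
A=\sum_{m,l}\frac1{m!\,l!}\int a_{m,l}(\theta|\vartheta)\;z'^\dagger(\theta_m)\cdots z'^\dagger(\theta_1)\,z'(\vartheta_1)\cdots z'(\vartheta_l),
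\]
with kernels of bounded operators $a_{m,l}:\Hs_l\to\Hs_m$, determined recursively by the $P_mAP_l$. For $\alpha_{m,l}=\|a_{m,l}\|/\sqrt{m!\,l!}$ the recursion gives
\[
\alpha_{m,l}\leq1+\sum_{j\geq1}\binom mj^{1/2}\binom lj^{1/2}\alpha_{m-j,l-j}.
\]
Hence $\|a_{m,l}\|\leq(Cn)^{Cn}$ for $n=m+l\geq1$. Also $a_{n,0}=\sqrt{n!}\,\xi_n$.

By (W4) and the symmetry of the kernels, $[z(x),A]$ has the same expansion with $\mathcal T(x)\,a_{m+1,l}(x,\theta|\vartheta)$ placed between the creation and the annihilation operators. For $[A,z^\dagger(x)]$ one has $\mathcal T(x-i\pi)\,a_{m,l+1}(\theta|x,\vartheta)$ instead. We claim that for $h\in H^2_+$
\begin{equation}\label{cross}
\int h(x+i\pi)\cdot a_{m+1,l}(x,\theta|\vartheta)\,dx=\int h(x)\cdot a_{m,l+1}(\theta|x,\vartheta)\,dx .
\end{equation}
Take the block of $[\phi(h),A]=0$ from $\Hs_l$ to $\Hs_m$ and use induction on $m+l$. In a term with spectator particles, $h(x)\mathcal T(x-i\pi)$ belongs to $H^2_+$ for fixed spectator rapidities. Such terms cancel by the induction hypothesis. The term without spectators is (\ref{cross}).

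Let the $h_j$ have Fourier transforms in $C_c^\infty$, and consider $\int\xi_n(\theta)\cdot\bigotimes_jh_j(\theta_j-x_j)\,d^n\theta$. This function of $x$ is entire and bounded in every tube with bounded base. By (\ref{cross}) it is at most $(Cn)^{Cn}\prod\|h_j\|_2$ when $\im x$ is one of the vertices $(-\pi,\dots,-\pi,0,\dots,0)$. The three-lines theorem extends this bound to their convex hull. Thus $\xi_n$ is a Fourier--Laplace transform, holomorphic in the tube, and it obeys the same bound on product test functions at each height. The mean value over a polydisc of radius $d/3$ gives (\ref{tube}).

\subsection{A Coulomb gas bound}

Put $g=\xi_n/\prod_{i<j}F(x_j-x_i)$. Then $g$ extends holomorphically to the polystrip $-\pi<\im x_j<0$, and $|g(x)|$ is at most its value at the point obtained by sorting the $x_j$ by imaginary part.

To prove this let $g_0=g\prod_{i<j}(x_j-x_i)$, which is holomorphic and tempered in the tube. By (\ref{Wat}), exchanging $x_j$ and $x_{j+1}$ multiplies its boundary value by $-\mathbf PR(x_{j+1}-x_j)$. Along a reduced word, starting from the sorted order, all arguments of $R$ lie in the upper half-plane. So $g_0$ continues to each permuted tube, by contractions. The convex hull of these tubes is the polystrip, and the Fourier--Laplace transform continues $g_0$ to it. Since $\mathbf PR(0)=1$, the function $g_0$ vanishes on the adjacent diagonals. By the exchange relation it vanishes on all diagonals. Hence $g$ is holomorphic.

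Put $\epsilon=(n+1)^{-3}$ and $a_j=\frac\pi2-j\epsilon$. Apply Poisson's inequality for $\log|g|$ in each variable, in the strips $|\im x_j+\frac\pi2|<a_j$. It gives
\[
\log|g(\theta-\tfrac{i\pi}2)|\leq\mathbb E\log|g(Z)|,\qquad Z_j=\theta_j+X_j-\tfrac{i\pi}2\pm ia_j .
\]
Here the signs are fair, all random variables are independent, and $\mathbb Ee^{i\omega X_j}=1/\cosh a_j\omega$. After sorting, $Z$ lies in the tube with $d\geq\epsilon$. With $w(s+it)=\log|F(s+i|t|)|$, the bound (\ref{tube}) implies
\[
\log|\xi_n(\theta-\tfrac{i\pi}2)|\leq Cn\log(n+1)+\sum_{i<j}\big(w(\theta_j-\theta_i)-\mathbb E\,w(Z_j-Z_i)\big).
\]
For $i<j$ formula (\ref{F}) gives
\[
\mathbb E\,w(Z_j-Z_i)=\int_0^\infty\frac{\mu(\omega)}{\sinh\pi\omega}\Big(1-\cos\omega(\theta_j-\theta_i)\,\frac{\cosh\omega(\pi-a_i)}{\cosh\omega a_i}\Big)\frac{d\omega}\omega .
\]
The quotient lies between $1$ and $e^{2n\epsilon\omega}$. So the integral equals $w(\theta_j-\theta_i+i\pi)+O(n\epsilon)$, uniformly in $\theta$. Therefore
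\begin{gather*}
\log|\xi_n(\theta-\tfrac{i\pi}2)|\leq Cn\log(n+1)-\sum_{i<j}\mathcal G(\theta_j-\theta_i),\\
\mathcal G(s)=\int_0^\infty\mu(\omega)\tanh\frac{\pi\omega}2\,\cos\omega s\,\frac{d\omega}\omega .
\end{gather*}
The kernel $\mathcal G$ is positive definite and logarithmic at $0$. Potential theory was used for sinh-Gordon form factor integrals in \cite{Ko}.

Let $\mathcal G_n$ be the same integral with the extra factor $e^{-\omega/n}$. Write $\mu\tanh\frac{\pi\omega}2$ as $1-e^{-\omega}$ plus an exponentially decaying remainder. The first part contributes $\frac12\log(1+s^{-2})$ to $\mathcal G$, and one finds $\mathcal G\geq\mathcal G_n-C/n$ and $\mathcal G_n(0)\leq C\log(n+1)$. The weight $\omega^{-1}\mu\tanh\frac{\pi\omega}2$ is positive, and at least $c\,\omega$ on $(0,1)$. With $\nu(\omega)=\sum_je^{i\omega\theta_j}$ this yields
\[
\sum_{i<j}\mathcal G(\theta_j-\theta_i)\geq c\,\mathcal J-Cn\log(n+1),\qquad\mathcal J=\int_0^1\omega|\nu(\omega)|^2d\omega .
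\]
This proves the first bound in (a).

Suppose that half of the $\theta_j$ lie in $[-b,b]$, where $b=n^{1/3}$. Choose $\gamma\geq0$ with $\gamma\geq1$ on $[-b,b]$, whose Fourier transform is bounded by $Cb$ and supported in $[-1/b,1/b]$. Split the frequency integral at $1/(nb)$ and use $|\nu|\leq n$ on the lower part. Then
\[
\frac n2\leq\sum_j\gamma(\theta_j)\leq Cb\int_0^{1/b}|\nu|\,d\omega\leq C+Cb\sqrt{\mathcal J\log n}.
\]
So $\mathcal J\geq cn^{4/3}/\log n$ for large $n$, which proves the second bound in (a).

For (b), regard $\xi_n(\theta_1+z,\dots,\theta_n+z)$ as a function of $z$ with values in $L^2$ of the given set. By (W2), applied to $A$ and $A'$, it is holomorphic in the rectangle $|\re z|<1$, $|\im z|<\pi/2$. The translations by $\pm r$ cost at most a factor $\exp(nr\cosh(u+1))\leq e^n$, so the function is bounded by $e^n$. On the lower side it is at most $e^n(2u)^{n/2}\exp(-n^{5/4})$ by (a). The two-constants theorem at $z=0$ gives (b).

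\section{Proof of Proposition \ref{Pclus}}\label{aC}

We treat $u\to+\infty$; the other limit is identical. The method is asymptotic integration in the manner of Levinson. Fix $n\geq1$ and $B$. Put $\psi(x)=\psi_n(x)=\sqrt{n+1}\,\Lambda_{n+1}(x,\cdot)$, with values in $\K=L^2([-B,B]^n,V^{\otimes(n+1)})$. We label the first tensor factor by $0$. Note that $\psi_0=0$.

\subsection{Reduction to a differential equation}

By (\ref{FFL}), $\psi$ satisfies (\ref{FFc}) with $\sum\|G_j\|_\K\leq p$. For $n=1$ the source is the constant tensor $\tau$. By (\ref{Sas}), for $x\geq p$,
\[
T(x)=1-\frac{2\pi i}x\,\Theta+O\Big(\frac p{x^2}\Big),\qquad\Theta=\Delta\sum_j(\mathbf P-\mathbf K)_{0j}.
\]
On the adjoint subspace $\Theta=\frac\Delta2(N-3-\Cas)$, where $\Cas$ refers to the last $n$ factors. These factors carry only representations contained in $V\otimes\wedge^2V$, namely $V$, $\wedge^3V$ and the Young diagram $(2,1)$. Their Casimir values are $N-1$, $3N-9$ and $3N-3$. So the eigenvalues of $\Theta$ are
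\[
-\Delta,\qquad-(N-3)\Delta,\qquad-N\Delta .
\]
The largest is $-\Delta$ if $N\geq4$, and $0$ if $N=3$. In particular $\|\Theta\|\leq3$.

Put $e=(T-1)\psi$ and $s=\sum_jG_j\delta_{\theta_j}$. The Fourier transform of (\ref{FFc}) is
\[
2\sinh(\pi\omega)\,\hat\psi=e^{-\pi\omega}\hat e+\hat s .
\]
Define $y$ by $\hat y=e^{-\omega^2}\hat\psi$. Then $\psi-y$ and $y'$ arise from $e$ through the multipliers
\[
\frac{(1-e^{-\omega^2})e^{-\pi\omega}}{2\sinh\pi\omega},\qquad\frac{i\omega\,e^{-\omega^2}e^{-\pi\omega}}{2\sinh\pi\omega},
\]
and from $s$ through the same multipliers without $e^{-\pi\omega}$. All four are bounded and holomorphic for $|\im\omega|\leq\frac12$. They therefore map $L^2[v,v+1]$ to $L^2[u,u+1]$ with norm at most $Ce^{-|u-v|/2}$. The last three have kernels bounded by $Ce^{-|x|/2}$. Put
\[
m(v)=\|\psi\|_{L^2([v,v+1],\K)},\qquad m^*(u)=\sup_{v\in\R}e^{-|v-u|/4}m(v)+e^{-u/4}\sum_j\|G_j\|_\K .
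\]
We have $\|T(x)-1\|\leq C/u$ for $x\geq u/2\geq p$, and $\|T-1\|\leq2$ everywhere. Hence, for $u\geq p$,
\begin{equation}\label{ode1}
\|\psi-y\|_{L^2[u,u+1]}+\|y'(u)\|\leq Cm^*(u)/u .
\end{equation}
In the convolution which gives $y'(u)$ we now insert the expansion of $T$, and replace $\psi(x)$ by $y(u)$ using (\ref{ode1}). The kernel has integral $i/2\pi$. So for $u\geq p$
\begin{equation}\label{ode2}
\Big\|y'(u)-\frac\Theta u\,y(u)\Big\|\leq\frac{p\,m^*(u)}{u^2}.
\end{equation}

\subsection{The limit}

Let $\alpha$ be the largest eigenvalue of $\Theta$. We know that $m^*(u)=O(u^\beta)$ for some $\beta$. Integrating (\ref{ode2}) in each eigenspace and using (\ref{ode1}), we may replace $\beta$ by $\max(\alpha,\beta-\frac12)$. After finitely many steps $m^*(u)=O(u^\alpha)$. By (\ref{ode2}) and (\ref{ode1}), $u^{-\alpha}\psi(u+\cdot)$ then converges to a constant $\xi_n$ in the eigenspace $\Theta=\alpha$.

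To bound the limit, take $u_0=(nB)^C\geq n$ and put
\[
M=\sup_{u\geq u_0}u^{-\alpha}m(u)<\infty,\qquad M_0=u_0^{-\alpha}m^*(u_0).
\]
For $u\geq u_0$ we have $m^*(u)\leq Cu^\alpha(M+M_0)$. Integration of (\ref{ode2}) from $u_0$, together with (\ref{ode1}), gives $M\leq CM_0+C(p/u_0)(M+M_0)$. For a sufficiently large exponent in $u_0$ it follows that
\begin{equation}\label{Mb}
M\leq Cu_0\,m^*(u_0)\leq p ,
\end{equation}
where the last step uses (\ref{FFL}). So $\xi$ is tempered. For $1\leq u\leq u_0$ the bound $u^{-\alpha}m(u)\leq p$ follows directly from (\ref{FFL}).

We show that $\xi$ is a solution. Take the component $n+1$ of (\ref{FFL}), with the first rapidity $x\in[u,u+1]$ and the others in a fixed cube, and multiply it by $u^{-\alpha}\sqrt{n+1}$. Terms containing $h(x)$ tend to zero. The other terms of $\phi'(h)\Lambda$ are exactly $\phi'(h)$ applied to the sequence $u^{-\alpha}\psi_n(x)$. The other terms of $\phi(h)\Lambda$ are $\phi(h)$ applied to this sequence, except for one factor $\mathbf S$ between $x$ and the created or annihilated rapidity. This factor is unitary and tends to $1$ locally uniformly. The integral over the annihilated rapidity is dominated, because $u^{-\alpha}m(u)\leq p$ for every $B$ and $h$ decays rapidly. Hence each component of $\xi$ satisfies (\ref{FF}).

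For $N\geq4$ we have $\alpha=-\Delta$, so $\Cas=N-1$, as claimed. For $N=3$ we have $\alpha=0$ and the limit has $\Cas=0$. Its components $\xi_0$ and $\xi_1$ vanish, so $\xi=0$ by Lemma \ref{Lrig}(a). The component of $y$ with $\Theta=0$ can now be obtained by integrating (\ref{ode2}) from infinity. Its norm is at most $p\int_u^\infty m^*(v)v^{-2}dv$. With this change, the reduction of $\beta$, the convergence, the estimate (\ref{Mb}) and the last paragraph hold verbatim with $\alpha=-1=-\Delta$.

To prove (\ref{polylog}) we use (\ref{Mb}) directly for $n\leq(2B)^3+C$. For larger $n$ we improve the bound on $m^*(u_0)$. The sources and the values $|v|>2u_0$ contribute at most $p\,e^{-u_0/8}$ by (\ref{FFL}). For $|v|\leq2u_0$ choose $k=(nu_0)^C$ in Proposition \ref{Pcharge}, so that $\Lambda^{(k)}$ approximates $\Lambda$ within $e^{-n}$ on the relevant cube. Lemma \ref{Lmany}(b), with $n+1$ particles, $u=2u_0+1$ and $r=r_k$, gives $m(v)\leq p\,e^{-n}$. So $\|\xi\|_{n,B}\leq p\,e^{-n/8}$, and (\ref{polylog}) follows.

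\subsection{The limit is not zero}

For $n=1$ the function $\psi(x,\theta)$ is an antisymmetric tensor. On such tensors $\mathbf S$ acts as
\[
S_-(x)=\frac{S_+(x)}{b_\lambda(x)}=\exp\Big(2i\int_0^\infty e^{-\pi\omega}\mu(\omega)\sin\omega x\,\frac{d\omega}\omega\Big).
\]
For almost every $\theta$ and all scalar test functions $h$, equation (\ref{FFL}) says
\[
\int\big(h(x+i\pi)-S_-(x-\theta)\,h(x-i\pi)\big)\,\psi(x,\theta)\,dx=h(\theta)\,\tau .
\]
By Gaussian smoothing this extends to rapidly decreasing $h$ which are holomorphic near $|\im x|\leq\pi$. The function
\[
\Phi(x)=\exp\int_0^\infty e^{-\pi\omega}\mu(\omega)\,\frac{1-\cos\omega x}{\sinh\pi\omega}\,\frac{d\omega}\omega
\]
is holomorphic there. It satisfies $\Phi(0)=1$, $\Phi(x+i\pi)=S_-(x)\Phi(x-i\pi)$ and $|\Phi(x)|\leq C(1+|x|)^\Delta$. Take $h(x+\theta)=\Phi(x)e^{-x^2/X^2}$ with $X\geq1$. Only the Gaussian fails to satisfy the difference equation, so
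\[
|\tau|\leq C\int\frac{|x|}{X^2}\,e^{-x^2/X^2}\,(1+|x|)^\Delta\,|\psi(x+\theta,\theta)|\,dx .
\]
If $\xi_1^+=\xi_1^-=0$, the right side tends to zero in $L^2([-2,2],d\theta)$ as $X\to\infty$. This contradicts $\tau\neq0$ and completes the proof.

\end{document}
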